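\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\ma}{\mathsf{a}}
\newcommand{\mb}{\mathsf{b}}
\newcommand{\mc}{\mathsf{c}}
\newcommand{\md}{\mathsf{d}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
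\DeclareMathOperator{\dist}{dist}

\title[The nonorientable slice genus of torus knots]{The nonorientable slice genus of torus knots from a deformation of Khovanov homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We deform Khovanov homology over a space of Higgs fields on the formal disc, and show that a nonorientable surface determines a class that is invariant under changes of coordinate on the disc. It follows that Batson's nonorientable Milnor conjecture is asymptotically correct: every torus knot with pinch number $\vartheta$ has nonorientable slice genus greater than $\vartheta-2\sqrt{\vartheta}-6$. For each odd $p$, the conjecture holds exactly for all but finitely many $T_{p,q}$.
\end{abstract}

\section{Introduction}

The nonorientable slice genus $\gamma_4(K)$ is the least first Betti number of a smooth connected nonorientable surface in $D^4$ bounded by $K$. For a torus knot there is a natural candidate surface. A pinch move attaches a band between two adjacent strands on the torus and produces a smaller torus knot, and the pinch number $\vartheta(T_{p,q})$ counts the moves needed to reach the unknot. Batson \cite{Bat} conjectured, as an analogue of the Milnor conjecture, that $\gamma_4=\vartheta$. Lobb \cite{Lobb} found that one band can be saved for $T_{4,9}$, and Longo \cite{Longo} extended this to an infinite family.

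The lower bounds have been much further from $\vartheta$. The bounds from $\upsilon$ \cite{OSS} and from Ballinger's invariant $t$, defined by the $E(-1)$ spectral sequence \cite{Bal}, agree on torus knots and are sharp for certain families \cite{JVC}. Involutive Floer homology handles further families \cite{BKST}. As pointed out in \cite{BKST}, however, these bounds depend only on $q$ modulo $2p$, so they do not even show that $\gamma_4(T_{p,2p+1})>1$, although $\vartheta(T_{p,2p+1})=\lfloor p/2\rfloor$. We show that the conjecture is nearly true for every torus knot.

\begin{theorem}\label{main}
Let $2\le p<q$ be coprime and let $\vartheta=\vartheta(T_{p,q})$. Then
\[
0\le \vartheta-\gamma_4(T_{p,q})<2+2\sqrt{\vartheta p/q}+4p/q .
\]
In particular, the difference is always less than $2\sqrt\vartheta+6$, and it is at most $2$ when $q\ge 2p^2+8p$.
\end{theorem}

\begin{theorem}\label{odd}
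For each odd $p\ge3$, $\gamma_4(T_{p,q})=\vartheta(T_{p,q})$ for all but finitely many $q$.
\end{theorem}

Write $e(\Sigma)$ for the framing of $\partial\Sigma$ that extends to a nowhere zero normal field on $\Sigma$, which is minus the usual normal Euler number. The known inequality \cite{OSS,Bal} is
\begin{equation}\label{known}
e(\Sigma)/2-b_1(\Sigma)\le t(T_{p,q}).
\end{equation}
It is an equality for the pinch surface; see \cite{Sab,Coo} for consequences and extensions. What we prove is a bound in the other direction. Up to twice the error in Theorem~\ref{main}, $e(\Sigma)/2+b_1(\Sigma)$ is at least its value $t(T_{p,q})+2\vartheta$ on the pinch surface.

The proof uses a deformation of Khovanov homology whose parameter is a power series $g=uy+g_2y^2+\cdots$. It is built from the model of Cautis and Kamnitzer \cite{CK}, and the group of coordinate changes in $y$ acts on it. Adapting Ballinger's maps for nonorientable bands, we assign an invariant class to each surface. For a closed braid, this class is a section of a sheaf supported on a family of affine Springer fibers, and invariance confines its support to a few components of each fiber. A section with small support can be transported at small cost to the knot obtained by adding negative full twists, where its degree is easy to bound from below.

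We expect the deformation to recover Ballinger's complex on the line $g=uy$ and knot Floer homology at $g=uy+y^2$, up to mirroring. We neither prove nor use these identifications. Higgs fields enter through the Koszul duality familiar from the derived Satake equivalence \cite{BF}. The relation between full twists and line bundles is the one used in \cite{BR,GNR,OR}. Vector fields act on link homology in \cite{KR,GR}, though on the dot variable rather than on $y$. The idea that regularity at a very singular spectral curve constrains invariants defined at a nodal one comes from superconformal simple type \cite{MMP}.

\section{Preliminaries on matrix factorizations}

We work over $\C$, and all functors and fiber products are derived. Let $f\colon Y\to N$ be a map of smooth varieties, let $o\in N$, and put $Z=Y\times_N o$. Choose coordinates $\sigma_\alpha$ at $o$, with dual basis $\phi_\alpha$ of $T_oN$, and let $R=\C[\phi_\alpha]$, with each $\phi_\alpha$ in cohomological degree $2$.

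A coherent complex on $Z$ is a complex on $Y$ with anticommuting nullhomotopies $h_\alpha$ of the functions $f^*\sigma_\alpha$. Adding $\sum\phi_\alpha h_\alpha$ to its differential gives a matrix factorization of $\sum\phi_\alpha f^*\sigma_\alpha$. For two such factorizations, $\sHom(\cG',\cG)$ is a complex of $\cO_Y\otimes R$-modules with coherent cohomology supported on $f^{-1}(o)$. Its hypercohomology over any open set computes $\Ext_Z(\cG',\cG)$ there, and the resulting $R$-action does not depend on the coordinates \cite{Eis,Isik,AG}. These complexes can be base changed to any $R$-algebra, keeping a $\Z/2$ grading. If some $f^*\sigma_\alpha$ is a submersion, we may replace $Y$ by its zero set and drop the variable $\phi_\alpha$.

A first order deformation $v$ of $(Y,f)$ deforms $Z$, and the obstruction to extending a complex is a natural transformation $\chi_v\colon\mathrm{id}\to\mathrm{id}[2]$. We use the following standard properties of these Eisenbud operators \cite{Eis,AG}.

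\begin{enumerate}
\item[(E1)] $\chi_v$ is linear in $v$, and is compatible with restriction to open sets and with base change in $R$. It acts in the same way through either argument of $\sHom(\cG',\cG)$.
\item[(E2)] $\chi_v$ vanishes on objects that extend. An integral functor whose kernel extends intertwines the corresponding operators.
\item[(E3)] If $v$ fixes $Y$ and changes $f^*\sigma_\alpha$ by $\varepsilon a_\alpha$, then $\chi_v=\sum a_\alpha\phi_\alpha$. This depends only on the $a_\alpha$ modulo the functions $f^*\sigma_\beta$.
\end{enumerate}
If a group acts on the deformation, scaling $\varepsilon$ by a character, then $\chi_v$ is defined in the equivariant derived category. Linearity, naturality and (E2) hold there as well.

\section{Defining the complex}

Let $\cO=\C[[y]]$, $L_0=\cO e_0\oplus\cO e_1$ and $\Lambda=\cO ye_0\oplus\cO e_1$. Let $\bG$ be the stabilizer of $\Lambda$ in $SL_2(\cO)\rtimes\Aut(\cO)$. The \emph{degree} of a morphism is its weight for the one-parameter subgroup that gives $y$ degree $-1$ and gives $e_1$ degree one more than $e_0$. We suppress cohomological shifts and twists by characters.

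For odd $n$, let $Y_n$ be the smooth projective variety of chains of lattices $L_0\supset L_1\supset\dots\supset L_n$ with each $\cE_i=L_{i-1}/L_i$ of length one. Map it to the affine Grassmannian $\Gr$ of $GL_2$ by $f(L_\bullet)=y^{-(n-1)/2}L_n$, and put
\[
Z_n=Y_n\times_{\Gr}\{\Lambda\}.
\]
This depends only on the formal neighborhood of $\Lambda$. That neighborhood is the increasing union of the $\bG$-invariant smooth formal schemes
\[
\{(1+M_1y^{-1}+\dots+M_ry^{-r})\Lambda\},
\]
where matrices are written in the basis $ye_0,e_1$. Any finite collection of the objects below comes from a single $r$, so the previous section applies.

The residue pairing identifies $T^*_\Lambda\Gr$ with $\operatorname{End}(\Lambda)\,dy$. The coordinate along the orbit $GL_2(\C)\cdot\Lambda$ is a submersion on every $Y_n$, so we drop its variable. Then $R$ is the ring of functions on the space of Higgs fields $X\,dy$, where $X$ is an endomorphism preserving both $L_0$ and $\Lambda$. Let $x\in R$ be the eigenvalue of $X$ on $L_0/\Lambda$, and let $z=\tr X(0)$. We mostly use the \emph{companion family}
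\begin{equation}\label{companion}
Xe_0=xe_0+e_1,\qquad Xe_1=ge_0-xe_1,\qquad g=uy+g_2y^2+g_3y^3+\cdots .
\end{equation}
Here $X^2=x^2+g$, and the functions $x$, $u$, $g_k$ have degrees $1$, $3$, $k+2$.

We now recall the functors of \cite{CK}, written for decreasing chains. The divisor $\{L_{i+1}=yL_{i-1}\}\subset Y_n$ is a $\mathbb P^1$-bundle over $Y_{n-2}$. Line bundles of fiber degree $-1$ on it define the cup functor $G_i$ and the cap functor, which up to shift is its adjoint $G_i^*$ on either side. On $\{L_j=L_j'\text{ for }j\ne i\}\subset Y_n\times Y_n$, the structure sheaf is the kernel of a crossing $T_i^{-1}$, and $\cE_{i+1}\otimes(\cE_i')^{-1}$ is the kernel of $T_i$. We take $T_i$ to be the positive braid generator. A short exact sequence of kernels gives the skein triangle
\begin{equation}\label{skein}
\mathrm{id}\longrightarrow T_i\longrightarrow G_iG_i^*\longrightarrow \mathrm{id}[1].
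\end{equation}
We use the shifts of \cite{CK} for oriented diagrams. A change of orientation alters these by a fixed multiple of the change in writhe.

All of these correspondences commute with $f$. An oriented tangle diagram $T$ therefore gives an $R$-linear, $\bG$-equivariant functor $\Phi_T$ between categories of coherent complexes on the $Z_n$.

\begin{defn}
Let $\one$ be the structure sheaf of the point $L_1=\Lambda$ of $Z_1$. For a based link $L$, drawn as a tangle with one endpoint at each end, let $C(L)=\operatorname{RHom}(\one,\Phi_L\one)$. This is a complex of $R$-modules, with homology $H(L)$. For the unknot it is $R$.
\end{defn}

\subsection{Invariance}

\begin{prop}
Up to equivariant $R$-linear isomorphism of degree zero, $\Phi_T$ depends only on the oriented tangle $T$.
\end{prop}
\begin{proof}
The kernels live on $Y_n\times_\Gr Y_m$, and pushing forward to $Y_n\times Y_m$ commutes with convolution. The tangle relations are proved for the pushed forward kernels in \cite[Theorem A]{CK}. After moving crossings to one side, each relation says that some convolution is a shifted line bundle on a smooth connected projective subvariety.

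Pushforward along a closed embedding detects cohomology sheaves and is fully faithful on sheaves. So each relation already holds on $Y_n\times_\Gr Y_m$. The isomorphism is unique up to scale, so it is equivariant up to a character of $SL_2(\cO)\rtimes\Aut(\cO)$. Such a character is detected by rescaling $y$, and \cite{CK} is equivariant for this rescaling.
\end{proof}

\subsection{Dots}

Deform $Y_n$ by letting $y$ act on $L_{i-1}/L_i$ by $-\varepsilon$, as in \cite{CK4}, and call the resulting operator the dot $x_i$. If $\zeta$ is a function on an open subset of $Y_n$ with values in $\mathfrak{gl}_2((y))$, then by (E3) the deformation $f\mapsto(1+\varepsilon\zeta)f$ has operator $\Res\tr(\zeta X)$. Here $\Res$ takes the coefficient of $y^{-1}$. In particular, $z$ is the operator of $f\mapsto(1+\varepsilon/y)f$.

\begin{lemma}\label{dots}
\begin{enumerate}
\item[(a)] Dots slide through crossings, and $x_i+x_{i+1}=z$ at a cup or cap. These relations hold equivariantly. On $\one$ we have $x_1=x$.
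\item[(b)] Suppose that $L_m=ML_0$ on an open subset of $Y_n$, where $M$ is a matrix of polynomials in $y$. Over this set the polar coefficients of $M^{-1}XM$ act by zero. The functions
\[
\tau_i=\Res y^{i-1}\tr(XM'M^{-1})
\]
act by zero for $i\ge2$, and $\tau_1$ acts by $x_1+\dots+x_m$.
\item[(c)] The unit and its composite with $x_i$ give an isomorphism $\mathrm{id}\oplus\mathrm{id}[-2]\to G_i^*G_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The crossing correspondence extends, exchanging the parameters of the two strands. It is flat because it is a relative divisor in a $\mathbb P^1$-bundle. The cup extends as $L_{i+1}=(y+\varepsilon)L_{i-1}$, which multiplies $f$ by $1+\varepsilon/y$. Now apply (E2). The last claim is the case $m=1$ of (b).

(b) For $\zeta\in\operatorname{End}(L_0)$, applying $1+\varepsilon M\zeta M^{-1}$ to $L_{m+1},\dots,L_n$ is an automorphism of the trivial deformation of the open set. Hence $\Res\tr(\zeta M^{-1}XM)$ acts by zero.

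Next apply $y\mapsto y+\varepsilon y^{i-1}$ to $L_1,\dots,L_m$, and apply $1+\varepsilon y^{i-1}M'M^{-1}$ to the later lattices. For $i\ge2$ this is again an automorphism of the trivial deformation. For $i=1$ it is an isomorphism onto the deformation defining $x_1+\dots+x_m$.

(c) The cone of the unit is $\mathrm{id}[-2]$, coming from $H^1$ of the normal bundle $\cO(-2)$ along the $\mathbb P^1$ fibers. The component of $x_i$ in it is the obstruction to deforming a fiber. The total space of this deformation is locally the Grothendieck resolution of $\mathfrak{sl}_2$ times a smooth variety. There the curve has normal bundle $\cO(-1)^2$, so the obstruction is nonzero.
\end{proof}

Thus a split circle contributes two generators, of degrees $\mp\frac12$, and the dot takes the first to the second. The inclusion of the first and the projection to the second are the birth and death maps. Both have degree $-\frac12$.

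Each map in \eqref{skein} corresponds to a band move. Let $e$ be the change in framing along the band.

\begin{lemma}\label{banddegree}
The map of a band has degree $\frac12+\frac34e$.
\end{lemma}
\begin{proof}
For an oriented band the degree is independent of the rest of the diagram. We may therefore close up the band so that it merges a two-component unlink to an unknot. The map is then onto by exactness and commutes with dots, so it has degree $\frac12$.

Changing orientations shows that the degree in general is $\frac12+ce$ for a constant $c$. Close up \eqref{skein} as a two-strand braid. Two of the bands are oriented, and the third undoes the M\"obius band of $T_{2,1}$, so it has $e=-2$. The three degrees sum to zero, which gives $c=\frac34$.
\end{proof}

\subsection{Full twists}

\begin{prop}\label{twist}
Over the companion family, the positive full twist on the first $m$ strands is isomorphic to tensoring with $\det(L_0/L_m)$. If these strands are coherently oriented, the section $\bigwedge_{j=1}^mX^{a_j}y^{b_j}e_0$ induces a map of degree $m(m-1)+\sum(a_j-b_j)$ from the complex of a link to the complex of the twisted link.
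\end{prop}
\begin{proof}
The formulas for the crossing kernels give $\cE_{i+1}\cong T_i\cE_iT_i$, where a line bundle stands for tensoring with it. By Lemma~\ref{dots}(b), every $\sHom$ is supported where $XL_1\subset L_1$. There $e_0\notin L_1$, since $e_0$ is a cyclic vector for $X$. The cone of $e_0\colon\cG\to\cG\otimes\cE_1$ therefore has acyclic endomorphism complex, and so it vanishes. Thus $\cE_1\cong\mathrm{id}$ and $\cE_j\cong T_{j-1}\cdots T_1T_1\cdots T_{j-1}$. The product of these braids for $j\le m$ is the full twist.

The composite $T_i^{-1}\to\mathrm{id}\to T_i$ of two oriented bands has degree $1$. On kernels it is multiplication by $y\colon\cE_i'\to\cE_{i+1}$, whose natural degree is $-1$. So each use of the relation $\cE_{i+1}\cong T_i\cE_iT_i$ adds $2$ to the degree, and the relation is used $\binom m2$ times.
\end{proof}

In particular, the section
\[
W_m=e_0\wedge Xe_0\wedge ye_0\wedge yXe_0\wedge y^2e_0\wedge\cdots\qquad(m\text{ factors})
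\]
induces a map of degree $3\lfloor m^2/4\rfloor$. Let $\widehat H(L)$ be the homology of the fiber of $C(L)$ at $x=0$, $g=y$.

\begin{cor}\label{generic}
For a knot $K$, the homology of the fiber of $C(K)$ is one-dimensional at each point of the companion family with $(x,u)\ne(0,0)$. For a link with $\ell$ components, $\widehat H(L)$ is free of rank one over $\C[x_2,\dots,x_\ell]/(x_i^2)$, where the $x_i$ are dots on the closed components.
\end{cor}
\begin{proof}
At these points the curve $X^2=x^2+g$ is smooth over $y=0$, so there are finitely many $X$-invariant lattices of colength two. A section of $\det(L_0/L_2)$ vanishing at none of them induces an isomorphism, which commutes with dots by naturality. After an isotopy, any crossing change is a full twist on the first two strands. This reduces the claims to unlinks. For these, use Lemma~\ref{dots}(c), together with the relation $x_i^2=x^2$ given by Lemma~\ref{dots}(b) with $m=1$.
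\end{proof}

\section{Cobordism maps}

The deformations defining $x_1$ and $z$ extend to a $\bG$-equivariant two-parameter formal family with special fiber $Z_1$. Let $\iota$ be the inclusion of this fiber, and put $\bar\one=\iota^*\iota_*\one$. This object extends over the family, so $x_1$ and $z$ vanish on it equivariantly. Forgetting the action, it is the Koszul complex of $x$ and $z$ on $\one$. Hence $\Ext(\one,\Phi_L\bar\one)$ is the homology of $C(L)$ restricted to $x=z=0$.

\begin{defn}
An invariant class of $L$ is a morphism $\one\to\Phi_L\bar\one$ in the $\bG$-equivariant derived category, up to a shift and a twist by a character.
\end{defn}

An invariant class has an image in $\widehat H(L)$. The next construction follows the idea of the band maps in \cite{Bal}, which use the homotopy that slides a dot along the knot.

\begin{lemma}\label{band}
Suppose that a nonorientable band changes a knot $K_0$ to a knot $K_1$, and changes the framing by $e$. If $K_0$ has an invariant class $\xi$ that is nonzero in $\widehat H(K_0)$, then $K_1$ has an invariant class of degree $\deg\xi+\frac32+\frac34e$ that is nonzero in $\widehat H(K_1)$.
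\end{lemma}
\begin{proof}
Put the basepoint next to the band, and move both to the top of the diagram. The knots are then the two planar closures of a tangle $T$ with one lower and three upper endpoints. Since both closures are knots, an arc of $T$ joins the first and third upper endpoints.

Let $D_0=G_1\one$, $D_\times=T_2D_0$ and $D_1=G_2\one$. Then \eqref{skein} gives a triangle
\[
D_0\xrightarrow{\,i\,}D_\times\xrightarrow{\,\pi\,}D_1\xrightarrow{\,s\,}D_0 .
\]
Morphisms from these three objects to $\Phi_T\bar\one$ compute the complexes of $K_0$, of a two-component link $L$, and of $K_1$.

The operator $c=x_2+x_3-z$ vanishes on $D_1$. Hence $cs=0$ and $\pi c=0$, so there are equivariant maps $j,j'\colon D_\times\to D_0$ with $c=ji$ on $D_0$ and $c=ij'$ on $D_\times$. On $\Phi_T\bar\one$ we have $z=x_2=x_1+x_3=0$, and on $D_0$ we have $x_1+x_2=z$. Therefore $\xi ji=\xi c=0$, and
\[
\xi j=\xi'\pi
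\]
for an invariant class $\xi'$ of $K_1$. The degrees of $i,\pi,s$ sum to zero, so $\deg\xi'=\deg\xi+1+\deg s$. By Lemma~\ref{banddegree} this is the stated degree.

The module $\Ext(D_\times,D_0)$ is the homology of an unknot, so it is free of rank one over $R$. By Lemma~\ref{dots}(c), $ji=c$ is nonzero modulo the augmentation ideal of $R$. So $j$ is a generator, and $j'$ is a multiple of $j$.

Now pass to $\widehat H$. The three groups have dimensions $1,2,1$, so $\xi=\zeta i$ for some $\zeta\in\widehat H(L)$. On $\widehat H(L)$ the operator $c$ is the dot of the closed component, while on $\widehat H(K_0)$ it is zero. Thus $\zeta$ is not in the image of $c$, and Corollary~\ref{generic} gives $0\ne\zeta c=\xi j'$. It follows that $\xi'\pi=\xi j\ne0$.
\end{proof}

\begin{prop}\label{surface}
If $K$ bounds a connected nonorientable surface $\Sigma\subset D^4$, then $K$ has an invariant class of degree $3\bigl(b_1(\Sigma)/2+e(\Sigma)/4\bigr)$ that is nonzero in $\widehat H(K)$.
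\end{prop}
\begin{proof}
By \cite{Kam} (see \cite[Theorem 4.6]{OSS}), $K$ is obtained from the unknot by a concordance, then $b_1(\Sigma)$ nonorientable bands with total framing $e(\Sigma)$, and then another concordance. Start with the natural map $\one\to\bar\one$. By Lemma~\ref{band}, it is enough to show that a concordance gives an equivariant map of degree zero that is nonzero on $\widehat H$.

Arrange the concordance as births, merges, splits and deaths, with a knot at the middle level. The degrees of these maps sum to zero. By \eqref{skein} and the dimensions in Corollary~\ref{generic}, a merge is surjective on $\widehat H$ and a split is injective. Both commute with dots. So births and merges take a generator of the module over the dots to a generator. Splits and deaths take a nonzero element killed by all dots to another such element.
\end{proof}

\section{Properties of invariant classes}\label{properties}

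Let the knot $K$ be the closure of a braid on $p\ge2$ strands, and let $K_k$ be the result of adding $k$ full twists. Cut open the leftmost strand and close the others on the right. Cutting the diagram just above the braid writes $C(K)=\operatorname{RHom}(\cG',\cG)$ on $Z_{2p-1}$.

Let $Q$ be the Quot scheme of length $p$ quotients of $\cO_{\mathbb P^1}^2$. It is smooth and projective of dimension $2p$, and we write $\cO(1)$ for its determinant bundle. Let $\cF$ be the pushforward of $\sHom(\cG',\cG)$ along $L_\bullet\mapsto L_0/L_p$, and let $\cH$ be its total cohomology sheaf. Over the companion family, Proposition~\ref{twist} says that replacing $K$ by $K_k$ replaces $\cF$ by $\cF(k)$. In particular,
\[
C(K_k)\cong R\Gamma(Q,\cF(k)).
\]
By Lemma~\ref{dots}, $\cH$ is supported on the set $\Sp$ of pairs $(L,X)$ in which $L\subset L_0$ is an $X$-invariant lattice of colength $p$. Sliding dots along the knot gives $\tau_1=px$.

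If $L_0/L\cong\cO/y^i\oplus\cO/y^j$, put $\dist L=|i-j|$. This number is preserved by $\bG$, and an upper bound on it is a closed condition. We use two subfamilies of \eqref{companion}:
\[
\bA=\{x=0,\ \deg g\le p+1\},\qquad \bB=\{g=uy+y^2\}.
\]
Let $\bB_0=\bA\cap\bB$, and let $X_0$ be its origin, where $g=y^2$. Call a point of $\bA$ \emph{nodal} if $u=0$ and $g_2\ne0$.

\begin{lemma}\label{transport}
Let $\mathfrak n$ be the space of Higgs fields with $x=0$ and $\tr X=0$, and let $\xi$ be an invariant class of $K$. The action map $\bG\times\bB_0\to\mathfrak n$ is smooth along $\bG\times X_0$, and the orbit of $X_0$ contains every nodal point. Near $\bG\times X_0$, the pullback of $(\cH,\xi)$ from $\mathfrak n$ is identified, by the action on lattices, with the pullback of the corresponding pair over $\bB_0$.
\end{lemma}
\begin{proof}
Use the coefficients of $\log(1+M_1y^{-1}+\cdots)$ as coordinates on $\Gr$. Their traces vanish identically on $Y_n$, so $\cF$ is pulled back from the space of traceless Higgs fields. The sheaf $\cH$ over $\mathfrak n$ is therefore the restriction of the one over $x=z=0$. The latter is a sheaf of Ext groups of equivariant objects. Hence $\cH$ is equivariant, and $\xi$ is an eigenvector for $\bG$. All of this is pulled back from finite-dimensional quotients of $\bG$ and $\mathfrak n$.

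A point of $\mathfrak n$ for which $e_0$ is cyclic can be conjugated into the form \eqref{companion}, and $\Aut(\cO)$ acts on $g\,dy^2$ as on a quadratic differential. If $g$ has order two, the coordinate $\tilde y$ defined by $\tilde y^2/2=\int\sqrt g\,dy$ makes this differential $\tilde y^2d\tilde y^2$. So the orbit of $X_0$ is an open subset of a hypersurface, it contains the nodal points, and it is transverse to $\bB_0$. Equivariant sheaves are Tor-independent from a transverse slice, so restriction to $\bB_0$ commutes with taking cohomology near $X_0$. The claim follows.
\end{proof}

In the same way, all points of $\bA$ with $u\ne0$ lie in one orbit. An invariant class that is nonzero in $\widehat H(K)$ therefore generates $H(K)$ over all of them.

\subsection{Supports and residues}

In this subsection the base is $\bA$. Let $Q^\circ\cong\C^{2p}$ be the chart of $Q$ on which the factors of $W_p$ form a basis of the quotient. Its points correspond to the column spans of the matrices
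\[
M=\begin{pmatrix}\ma&\mc\\ \mb&\md\end{pmatrix}.
\]
Here $\ma$ and $\md$ are monic of degrees $\lceil p/2\rceil$ and $\lfloor p/2\rfloor$, while $\deg\mc<\deg\ma$ and $\deg\mb<\deg\md$. The origin is the point where all lower coefficients vanish. Let $\Sp_0=\{0\}\times\bA$, let $S$ be the coordinate ring of $Q^\circ\times\bA$, and let $\bar S=S/(g_2,g_3,\dots)$.

\begin{lemma}\label{dimension}
Over $u\ne0$ we have $\Sp=\Sp_0$. The set $\Sp$ has codimension $2p$ in $Q\times\bA$, and each component of that codimension other than $\Sp_0$ has a nodal generic point.
\end{lemma}
\begin{proof}
An invariant lattice with $\dist L=j$ has the form $y^{(p-j)/2}L'$ with $L_0/L'\cong\cO/y^j$. The vector $e_0$ generates this quotient. So $L$ is determined by the element $\beta\in\cO/y^j$ through which $X$ acts, and $\beta^2=g$.

Let $s$ be the order of $g$. If $j\le s$, the solutions form a space of dimension $\lfloor j/2\rfloor$. If $j>s$, then $s$ is even and $\beta\equiv\pm\sqrt g$ modulo $y^{j-s/2}$, which gives dimension $s/2$. For $s=1$ only the origin remains. In general the fiber has dimension at most $\min(s,p)/2$. The locus of order $s$ has codimension $s-1$, which equals $s/2$ for $s=2$ and exceeds it for $s\ge3$. Finally, the point $g=0$ has codimension $p+1$.
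\end{proof}

\begin{lemma}\label{cut}
Let $J\ge0$ have the parity of $p$. There are $\lfloor J/2\rfloor$ functions $t_i\in S$ that annihilate the cohomology of $\cF$ over $Q^\circ$ and have the following properties. In $\bar S$ they factor as $t_i=u\theta_i$, and every point of $\Sp\cap\operatorname{Spec}\bar S$ with $\dist L\le J$ and all $\theta_i=0$ lies in $\Sp_0$.
\end{lemma}
\begin{proof}
The cohomology is killed by the equations $\det M=y^p$ and $XL\subset L$, and by all of the functions
\[
\tau_i=\Res y^{i-1-p}\bigl(g(\mb'\md-\md'\mb)+\mc'\ma-\ma'\mc\bigr),\qquad i\ge1 .
\]
Work in $\bar S$, modulo these equations.

If $p$ is even, applying $X$ to the first column of $M$ gives $\mc=u(y\mb-\mb_0\ma)$, where $\mb_0$ is the coefficient of $y^{p/2-1}$ in $\mb$. If $p$ is odd, applying $X$ to the second column gives $\mc=u\mb+\mc_0\md$, where $\mc_0$ is the coefficient of $y^{(p-1)/2}$ in $\mc$. In that case $\tau_1=-\mc_0$, so $\mc=u\mb$ modulo $\tau_1$. Substituting these expressions for $\mc$ makes each $\tau_i$ an explicit multiple $u\theta_i$ of $u$. Lift $u\theta_i$ to an element $t_i$ of the annihilator in $S$.

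A point of $\Sp\cap\operatorname{Spec}\bar S$ with $u\ne0$ lies in $\Sp_0$. At a point with $u=0$ we have $\mc=0$, and $\ma,\md$ are powers of $y$. Write $\psi=\mb/\ma=\sum_{l\ge1}\psi_ly^{-l}$. For both parities of $p$,
\[
\theta_i=\Res y^{i-1}\bigl(y\psi'+(y\psi)'\bigr)=(1-2i)\psi_i .
\]
The condition $\dist L\le J$ says that $\psi_l=0$ for $l>\lceil J/2\rceil$. When $p$ is odd, $\psi_1=0$ automatically. Use the remaining $\lfloor J/2\rfloor$ values of $i$.
\end{proof}

Over $u\ne0$, multiplication by $W_p$ is an isomorphism $\cF(k-1)\to\cF(k)$.

\begin{prop}\label{residue}
Let $\xi$ be a homology class of $C(K)$ over $\bA$. Suppose that its germ in $\cH$ vanishes at every nodal generic point of $\Sp$ with $\dist L>J$, where $J\equiv p\pmod2$. Let $\lambda\colon C(K_{-k})\to\cO_\bA$ be a chain map. Then the restriction of
\[
\rho=\lambda(W_p^{-k}\xi)\in\cO_\bA[u^{-1}]
\]
to the line $g=uy$ has a pole of order at most $\lfloor J/2\rfloor$.
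\end{prop}
\begin{proof}
By Grothendieck duality for $Q\times\bA\to\bA$, the map $\lambda$ corresponds to a map $\cF\to\omega_Q(k)[2p]$. This factors through local cohomology along $\Sp$. On $Q^\circ$, trivialize $\omega_Q(k)$ using the coordinates and $W_p$. Let
\[
\eta\in H^{2p}_{\Sp}(S)
\]
be the component in this group of the image of $\xi$. After inverting $u$, the set $\Sp$ becomes $\Sp_0$ and the other local cohomology groups vanish. The residue of $\eta$ at the origin is then $\rho$.

Since $S$ is regular and $\Sp$ has codimension $2p$, all associated primes of $H^{2p}_\Sp(S)$ have height $2p$. By Lemma~\ref{dimension} and the hypothesis, $\eta$ therefore lies in $H^{2p}_{\Sp'}(S)$, where $\Sp'=\Sp\cap\{\dist\le J\}$.

Let $\mathcal K(t)$ be the Koszul complex of the functions in Lemma~\ref{cut}, beginning in degree zero. The class $\eta$ lies in the lowest nonzero local cohomology group and is killed by the $t_i$. So it lifts to $\mathcal K(t)\otimes R\Gamma_{\Sp'}(S)$. Base change to $\bar S$, and apply the chain map $\mathcal K(u\theta)\to\mathcal K(\theta)$, which is multiplication by $u^{\lfloor J/2\rfloor}$ in degree zero. By Lemma~\ref{cut},
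\[
\mathcal K(\theta)\otimes R\Gamma_{\Sp'}(\bar S)\cong\mathcal K(\theta)\otimes R\Gamma_{\Sp_0}(\bar S).
\]
Projecting to degree zero of the Koszul complex gives a class in $H^{2p}_{\Sp_0}(\bar S)$ whose residue is the restriction of $u^{\lfloor J/2\rfloor}\rho$. The residue of any class in this group lies in $\C[u]$.
\end{proof}

\section{Computations}

Tile a $p\times q$ rectangle by repeatedly removing the largest possible square, and let $m_1,m_2,\dots$ be the side lengths. For coprime $p,q$ we have $\sum m_i^2=pq$ and $\sum m_i=p+q-1$. The knot $T_{p,q}$ is obtained from the unknot by full twists on $m_i$ strands. Let $o(p,q)$ be the number of odd $m_i$, and put
\[
n(p,q)=\sum\lfloor m_i^2/4\rfloor=\bigl(pq-o(p,q)\bigr)/4 .
\]
Ballinger's recursion \cite{Bal} says that $t(T_{p,q})=2n(p,q)$.

\begin{lemma}\label{pinch}
Let $2\le p<q$, $k=\lceil q/p\rceil$ and $\vartheta=\vartheta(T_{p,q})$. Then $\vartheta\le p/2$ and
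\[
n(p,q)+n(p,kp-q)=k\lfloor p^2/4\rfloor-\vartheta .
\]
Moreover $o(p,q)=2\vartheta$ if $p$ is even, and $o(p,q)\le2\vartheta+k$ if $p$ is odd.
\end{lemma}
\begin{proof}
A pinch replaces $(p,q)$ by the difference of its two Farey parents \cite[Lemma 2.1]{JVC}, which preserves both parities. It lowers $o$ by two. This is clear for $(1,m)\mapsto(1,m-2)$. The general case follows by induction, since for $2\le p<q$ pinching commutes with $(p,q)\mapsto(p,q-p)$.

After $\vartheta$ pinches we reach $(0,1)$ if $p$ is even, and $(1,s)$ with $s\in\{k-1,k\}$ if $p$ is odd. Each pinch lowers the first coordinate by at least two, so $\vartheta\le p/2$. We get $o(p,q)=2\vartheta$ or $2\vartheta+s$, respectively. The involution $(r,r')\mapsto(r,kr-r')$ commutes with these steps up to sign. Hence $o(p,kp-q)=2\vartheta$ or $2\vartheta+k-s$, and the formula follows.
\end{proof}

\subsection{Torus knots at a node}

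Over $\bB$, put $U=u/2+x$, $V=u/2-x$ and $X_\pm=y+u/2\pm X$. The cyclic vector $e_0$ identifies $L_0$ with functions on the conic $X_+X_-=UV$, and $\Lambda$ with the ideal of the point $(U,V)$. Consider the following sections of $\cO(1)$:
\[
v_a=1\wedge X_+\wedge\dots\wedge X_+^a\wedge X_-\wedge\dots\wedge X_-^{p-1-a},\qquad 0\le a<p .
\]
The fiber of $\Sp$ over $X_0$ is a chain of rational curves $\Gamma_1,\dots,\Gamma_{p-1}$. A general point of $\Gamma_a$ is an ideal $(X_+^a-cX_-^{p-a})$ with $c\in\C^*$, and it has $\dist=|2a-p|+2$. Only $v_{a-1}$ and $v_a$ are nonzero on $\Gamma_a$. The $v_a$ have no common zero on this fiber, and so by homogeneity they have none on $\Sp$.

By Corollary~\ref{generic}, the homology of a knot over $\bB$ is a line bundle away from the origin. Call its parity even. Modulo torsion, the homology is then isomorphic to a unique ideal $I(K)\subset\C[U,V]$ of finite colength.

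A section of $\cO(1)$ maps $I(K)$ to $I(K_1)$ by multiplication by a polynomial. At the generic point of $\bB$, the relation $\tau_1=px$ forces the support of $\cF$ to be the $p$th power of the ideal of $(U,V)$. So, up to a common factor, these polynomials are Wronskians at that point. The polynomials of the $v_a$ have no common factor, because the $v_a$ generate $\cO(1)$. Substituting $X_-=UV/X_+$, we find that up to a nonzero constant $v_a$ acts by
\begin{equation}\label{wronskian}
U^{a(a+1)/2}V^{b(b+1)/2},\qquad a+b=p-1 .
\end{equation}
Likewise, $W_p$ acts by a homogeneous polynomial of degree $\lfloor p^2/4\rfloor$. Let $I_p$ be the ideal generated by the monomials \eqref{wronskian}.

For coprime $p,q>0$, put $g_K=(p-1)(q-1)/2$, and say that $U^iV^j$ has \emph{position} $m=i-j+g_K$. The number of elements of the semigroup $\langle p,q\rangle$ that are less than $m$ is
\[
\nu(m)=\max_{0\le a\le p}\nu_a(m),\qquad\text{where}\quad \nu_a(m)=\sum_{0\le l<a}\left\lceil\frac{m-lq}{p}\right\rceil .
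\]
We have $\nu(m)=\nu_a(m)$ for $(a-1)q-p<m\le aq$. Let $I_{p,q}$ be the ideal spanned by the monomials with $i\ge\nu(m)$. This is the usual staircase ideal of $T_{p,q}$. Its colength is the sum of the torsion coefficients of the Alexander polynomial, namely $(p^2-1)(q^2-1)/24$.

\begin{prop}\label{staircase}
For coprime $p,q>0$, the homology of $T_{p,q}$ over $\bB$ is $I_{p,q}=\prod I_{m_i}$. Its homology over $\bB_0$ is $I_{p,q}/xI_{p,q}$.
\end{prop}
\begin{proof}
We may localize at the origin. We first prove two statements about homology over $\bB_0$, by induction on $p+|q|$: the odd homology of $T_{p,q}$ vanishes for $q>0$, and the even homology is torsion-free for $q<0$. Both hold for unknots. For the inductive step let $K_k=T_{p,q_0+kp}$ with $0<q_0<p$, and assume the statements for $K_0$ and $K_{-1}$.

Choose generic linear combinations $s,s'$ of the $v_a$. They have no common zero on $\Sp$, so $s'$ identifies the cones $N_k$ of $s\colon C(K_{k-1})\to C(K_k)$ for all $k$. The map $s$ is generically an isomorphism, so it is injective on the even homology of $K_{-1}$. Since $K_0$ has no odd homology, neither does $N_0$, and hence neither does any $N_k$. Therefore $s$ is always surjective on odd homology and injective on even homology. This proves both statements for all $k$.

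Now let $q>0$. By Nakayama's lemma there is no odd homology over $\bB$, and $x$ acts injectively on the even homology. Any torsion is supported at the origin, so there is none. The homology is thus $I(K)$ over $\bB$ and $I(K)/xI(K)$ over $\bB_0$.

To identify the ideal, define for any knot, over $\bB$,
\[
\chi(K)=\operatorname{colength}I(K)-\operatorname{length}H^{\mathrm{even}}_{\mathrm{tors}}+\operatorname{length}H^{\mathrm{odd}} .
\]
The sections $s,s'$ give a triangle $C(K_{k-1})\to C(K_k)^2\to C(K_{k+1})$. Compare it with the Koszul complex of the two corresponding polynomials. This shows that the second difference of $\chi(K_k)$ is the multiplicity of $I_p$. That multiplicity is twice the area under the Newton polygon, which is
\[
\sum_{a=1}^{p-1}a(p-a)^2=p^2(p^2-1)/12 .
\]
The same induction now gives $\chi(T_{p,q})=(p^2-1)(q^2-1)/24$. So $I(T_{p,q})$ and $I_{p,q}$ have the same colength for $q>0$.

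By \eqref{wronskian}, $\prod I_{m_i}\subset I(T_{p,q})$. It remains to show that $I_{p,q+p}\subset I_pI_{p,q}$, which is a case of the semigroup formula in \cite{BN}. Given a position for $(p,q+p)$, write it as $m+ap$ with $0\le a<p$ and $aq-p<m\le(a+1)q$. Here we omit the left inequality if $a=0$ and the right one if $a=p-1$. The formula for $\nu_{a+1}$ then gives
\[
\nu^{p,q}(m)+a(a+1)/2\le\nu^{p,q+p}(m+ap).
\]
So every monomial of $I_{p,q+p}$ in that position lies in $v_aI_{p,q}$.
\end{proof}

From now on, $2\le p<q$, $K=T_{p,q}$, $\kappa=q/p$ and $n=n(p,q)$.

\begin{prop}\label{support}
Let $0\le d<\vartheta$ and $\delta=|2a-p|\ge2$, and suppose that
\begin{equation}\label{far}
\delta\Bigl(\tfrac14\kappa(\delta-2)-\sqrt{d\kappa}-1\Bigr)\ge\vartheta-d .
\end{equation}
Then over $\bB_0$, every monomial $\mu\in I_{p,q}$ of total degree $n+d$ has zero germ in $\cH$ at the generic point of $\Gamma_a$.
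\end{prop}
\begin{proof}
By symmetry we may assume that $a>b=p-a$. Let $w=U^a/V^b$, which is a constant multiple of $v_a/v_{a-1}$. Over $\bB$, the cohomology of $\cF$ on $\{v_{a-1}v_a\ne0\}$ is a direct limit of the ideals $I(K_{2k})$. So it is torsion-free and contains $I_{p,q}[w^{\pm1}]$.

Suppose that $\mu V^l/U^{l+1}\in I_{p,q}[w^{\pm1}]$ for $0\le l<b$. Then modulo $U-V$ we have
\[
\mu\equiv\mu V^b/U^b=\mu U^{\delta}/w .
\]
Since $1-U^\delta/w$ is a unit at the generic point of $\Gamma_a$, the germ of $\mu$ vanishes.

Put $h_a(m)=2\nu_a(m)-m+g_K$, so that $h_a(m+p)=h_a(m)+2a-p$. Since $\nu=\nu_a$ on an interval of length at least $p$, a Laurent monomial of position $m$ lies in $I_{p,q}[w^{\pm1}]$ as soon as its total degree is at least $h_a(m)$. It therefore suffices to show that $h_a(m)<n+d$ whenever $m$ is less than the position of $\mu$.

We first bound that position. Write $\mu$ as a product of generators of the ideals $I_{m_i}$ and a monomial of degree $d'$. By \eqref{wronskian}, a generator of degree $\lfloor m_i^2/4\rfloor+d_i$ has exponents differing by at most $m_i\sqrt{d_i}$ if $m_i$ is odd, and by at most $m_i(\sqrt{d_i}+\frac12)$ if $m_i$ is even. Here $d'+\sum d_i=d$. By Cauchy--Schwarz and the inequality $pq\ge4d$,
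\[
d'+\sum m_i\sqrt{d_i}\le d'+\sqrt{pq(d-d')}\le\sqrt{pqd}.
\]
Since $g_K=(pq-\sum m_i)/2$, the relevant values of $m$ satisfy
\begin{equation}\label{position}
r:=\frac{m-pq/2}{p}\le\sqrt{d\kappa}-\frac1{2p}\sum_{m_i\text{ odd}}m_i .
\end{equation}

Next, $\nu_c(m)+\nu_{p-c}(m-cq)=\nu_p(m)=m-g_K$ for every $c$. This gives
\begin{equation}\label{dual}
h_c(m)+h_{p-c}(m-cq)=cq .
\end{equation}
Every monomial of $I_{p,q}$ has degree at least $n$, so $h_c\ge n$ wherever $\nu=\nu_c$.

Suppose that $p$ is even. Then $h_{p/2}$ is periodic, so it is at least $n$ everywhere. By \eqref{dual} and Lemma~\ref{pinch}, $h_{p/2}\le pq/2-n=n+\vartheta$. Adding the remaining $\delta/2$ terms of $2\nu_a$ gives
\[
h_a(m)<n+\vartheta+\delta(r+1)-\tfrac14\kappa\delta(\delta-2).
\]

Suppose that $p$ is odd, and let $c=(p-1)/2$. Then $h_c\ge n$ on $(cq-p,cq]$, so $h_c(m)\ge n-\lceil(m-cq)/p\rceil$ for all $m$. By \eqref{dual}, $h_{c+1}(m)<pq/2-n+r+1$. Adding the remaining $(\delta-1)/2$ terms and using Lemma~\ref{pinch} gives
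\[
h_a(m)<n+\vartheta+\tfrac12\lceil\kappa\rceil+\delta(r+1)-\tfrac14\kappa(\delta-1)^2 .
\]
The tiling has $\lfloor\kappa\rfloor$ squares of side $p$, so \eqref{position} gives $r\le\sqrt{d\kappa}-\frac12\lfloor\kappa\rfloor$. This absorbs the term $\frac12\lceil\kappa\rceil$.

In both cases
\[
h_a(m)<n+\vartheta+\delta\Bigl(\sqrt{d\kappa}+1-\tfrac14\kappa(\delta-2)\Bigr),
\]
and the right side is at most $n+d$ by \eqref{far}.
\end{proof}

\subsection{The genus bounds}

Let $\Sigma$ be a connected nonorientable surface bounded by $K=T_{p,q}$. Let $\xi$ be the class given by Proposition~\ref{surface}, and put
\[
d=b_1(\Sigma)/2+e(\Sigma)/4-n .
\]
By \eqref{known}, $b_1(\Sigma)\ge d$.

\begin{lemma}\label{degrees}
Over $\bB_0$, the class $\xi$ is represented by a homogeneous polynomial of degree $n+d$ in $I_{p,q}$. For $k=\lceil\kappa\rceil$ there is a chain map $\lambda\colon C(K_{-k})\to\cO_\bA$ such that $\lambda(W_p^{-k}\xi)$ is a nonzero constant multiple of $u^{d-\vartheta}$.
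\end{lemma}
\begin{proof}
Apply the maps $W_{m_i}$ to the generator for the unknot. This gives a class $\xi_0$ of $K$ of degree $3n$. Both $\xi$ and $\xi_0$ generate the homology over $\bA\cap\{u\ne0\}$, where the only units are constant multiples of powers of $u$. Comparing degrees shows that $\xi$ is a constant multiple of $u^d\xi_0$ there.

The grading of $\C[U,V]$ by total degree is the sum of the cohomological grading and the torus weight that gives both $y$ and $e_1/e_0$ weight one. Hence $\xi$ is homogeneous for it. The class $\xi_0$ has total degree $n$, so $\xi$ has total degree $n+d$.

The knot $K_{-k}$ is the mirror of $T_{p,kp-q}$, so it is unknotted by positive full twists that follow the tiling of the $p\times(kp-q)$ rectangle. Let $\lambda$ be the composite of the corresponding maps $W_m$. It is an isomorphism over $u\ne0$. So $\lambda(W_p^{-k}\xi)$ is a unit there, of degree
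\[
3\bigl(n+d-k\lfloor p^2/4\rfloor+n(p,kp-q)\bigr).
\]
By Lemma~\ref{pinch} this equals $3(d-\vartheta)$.
\end{proof}

In particular, $d$ is a nonnegative integer.

\begin{proof}[Proof of Theorem~\ref{main}]
The pinch surface gives $\gamma_4\le\vartheta$. Let $E=\vartheta-d$, so that $\vartheta-b_1(\Sigma)\le E$, and suppose that
\[
E\ge2+2\sqrt{\vartheta/\kappa}+4/\kappa .
\]
For $\delta\ge2E-2$ we then have $\frac14\kappa(\delta-2)\ge\sqrt{\vartheta\kappa}+2$. The left side of \eqref{far} is thus at least $\delta\ge E$.

By Lemma~\ref{degrees} and Proposition~\ref{support}, $\xi$ vanishes at the generic point of every $\Gamma_a$ on which $\dist\ge2E$. By Lemma~\ref{transport}, it vanishes at every nodal generic point of $\Sp$ with $\dist\ge2E$. Proposition~\ref{residue} therefore applies with $J\le2E-1$, and says that $\lambda(W_p^{-k}\xi)$ has a pole of order at most $E-1$. By Lemma~\ref{degrees} the order is exactly $E$, which is a contradiction.

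The last two assertions follow from $\kappa>1$ and $\vartheta\le p/2$, since $2\sqrt{\vartheta/\kappa}+4/\kappa\le1$ when $\kappa\ge4\vartheta+8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{odd}]
Fix $p=2c+1$ and $0<q_0<p$, and let $q=q_0+lp$ with $l$ large. Suppose that $d<\vartheta$. Then \eqref{far} holds for all $\delta\ge3$. So the class $\eta$ in the proof of Proposition~\ref{residue} is supported on $\Sp_0\cup P$, where $P$ is the locus $\dist=3$ in $\Sp\cap(Q^\circ\times\bA)$. We will show that its residue has no pole on the line $g=uy$, contradicting Lemma~\ref{degrees}.

In the notation of Lemma~\ref{dimension}, the points of $P$ have $u=0$ and $\beta=\beta_1y+\beta_2y^2$, with $\beta_1^2=g_2$ and $\beta_2\ne0$. Thus $P$ is smooth and irreducible, with coordinates $\beta_1,\beta_2,g_3,g_4,\dots$. Let $\ma_0$ be the coefficient of $y^c$ in $\ma$, and let $\mb_0$ be the coefficient of $y^{c-1}$ in $\mb$. On $P$ these equal $\beta_1/\beta_2$ and $-1/\beta_2$. Hence the function
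\[
F=g_2-g_3\ma_0+\tfrac14g_3^2\mb_0^2\in(g_2,g_3)S
\]
restricts to $(\beta_1-g_3/2\beta_2)^2$ on $P$. Its zero set in $P$ is irreducible, with a nodal generic point $\zeta$ at which $\beta\equiv\sqrt g$ modulo $y^3$. Under Lemma~\ref{transport}, $\zeta$ corresponds to the point $\Gamma_{c+1}\cap\Gamma_{c+2}$.

We claim that $\eta$ is divisible by $F$ at $\zeta$. We have $I_{p,q}=I_p^{\,l}I_{p,q_0}$, and $v_c$ is the only generator of $I_p$ of minimal degree. Since $d<\vartheta$, over $\bB_0$ the class $\xi$ is $v_c^{\,l-\vartheta}$ times a section of $\cH(\vartheta-l)$.

Up to a twist, the sheaf $\cH$ over $\bB_0$ is independent of $l$. Its subsheaf $\cH'$ of sections supported on $\dist\le3$ is therefore killed by a fixed power of the ideal of that locus. The section $v_c$ vanishes on $\Gamma_{c+2}$. So near $\Gamma_{c+1}\cap\Gamma_{c+2}$, a fixed power of $v_c$ multiplies $\cH$ into $\cH'$.

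Now apply Lemma~\ref{transport}. There is a constant $N$, independent of $l$ and $\Sigma$, such that the germ of $\eta$ at $\zeta$ lies in $\mathfrak m_\zeta^{\,l-N}$ times a submodule killed by $\mathcal I_P^N$. The ideal $(F)+\mathcal I_P^N$ contains a power of $\mathfrak m_\zeta$, so the claim holds for large $l$.

On the complement of $\Sp_0$, the cokernel of $F$ on $H^{2p}_P(\cO)$ embeds in $H^{2p}_{P\cap\{F=0\}}(\cO/F)$. The only associated point of this module is $\zeta$, so $\eta$ is divisible by $F$ in $H^{2p}_P(\cO)$. Since $\Sp_0$ is a complete intersection, the sequence
\[
0\to H^{2p}_{\Sp_0}(S)\to H^{2p}_{\Sp_0\cup P}(S)\to H^{2p}_P(\cO)\to0
\]
is exact. Hence $\eta=\eta_0+F\eta'$ with $\eta_0\in H^{2p}_{\Sp_0}(S)$. The residue of $\eta_0$ has no pole. The residue of $F\eta'$ vanishes on the line $g=uy$, because $F\in(g_2,g_3)S$. This is the desired contradiction, so $b_1(\Sigma)\ge d\ge\vartheta$. There are finitely many choices of $q_0$, and the theorem follows.
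\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} D. Arinkin and D. Gaitsgory, \emph{Singular support of coherent sheaves and the geometric Langlands conjecture}, Selecta Math. 21 (2015).

\bibitem{Bal} W. Ballinger, \emph{Concordance invariants from the $E(-1)$ spectral sequence on Khovanov homology}, arXiv:2004.10807.

\bibitem{Bat} J. Batson, \emph{Nonorientable slice genus can be arbitrarily large}, Math. Res. Lett. 21 (2014).

\bibitem{BF} R. Bezrukavnikov and M. Finkelberg, \emph{Equivariant Satake category and Kostant--Whittaker reduction}, Mosc. Math. J. 8 (2008).

\bibitem{BR} R. Bezrukavnikov and S. Riche, \emph{Affine braid group actions on derived categories of Springer resolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem{BKST} F. Binns, S. Kang, J. Simone and P. Tru\"ol, \emph{On the nonorientable four-ball genus of torus knots}, arXiv:2109.09187.

\bibitem{BN} J. Bodn\'ar and A. N\'emethi, \emph{Lattice cohomology and rational cuspidal curves}, Math. Res. Lett. 23 (2016).

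\bibitem{CK} S. Cautis and J. Kamnitzer, \emph{Knot homology via derived categories of coherent sheaves I, $\mathfrak{sl}(2)$ case}, Duke Math. J. 142 (2008), arXiv:math/0701194.

\bibitem{CK4} S. Cautis and J. Kamnitzer, \emph{Knot homology via derived categories of coherent sheaves IV, coloured links}, arXiv:1410.7156.

\bibitem{Coo} B. Cooper, \emph{Non-orientable surfaces bounded by links of plane curve singularities}, arXiv:2612.51033.

\bibitem{Eis} D. Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. 260 (1980).

\bibitem{GNR} E. Gorsky, A. Negu\c{t} and J. Rasmussen, \emph{Flag Hilbert schemes, colored projectors and Khovanov--Rozansky homology}, arXiv:1608.07308.

\bibitem{GR} A. Gu\'erin and F. Roz, \emph{An action of the Witt algebra on Khovanov--Rozansky homology}, arXiv:2501.19096.

\bibitem{Isik} M. U. Isik, \emph{Equivalence of the derived category of a variety with a singularity category}, Int. Math. Res. Not. (2013).

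\bibitem{JVC} S. Jabuka and C. Van Cott, \emph{On a nonorientable analogue of the Milnor conjecture}, arXiv:1809.01779.

\bibitem{Kam} S. Kamada, \emph{Nonorientable surfaces in 4-space}, Osaka J. Math. 26 (1989).

\bibitem{KR} M. Khovanov and L. Rozansky, \emph{Positive half of the Witt algebra acts on triply graded link homology}, arXiv:1305.1642.

\bibitem{Lobb} A. Lobb, \emph{A counterexample to Batson's conjecture}, Math. Res. Lett. 26 (2019).

\bibitem{Longo} V. Longo, \emph{An infinite family of counterexamples to Batson's conjecture}, 2020.

\bibitem{MMP} M. Mari\~no, G. Moore and G. Peradze, \emph{Superconformal invariance and the geography of four-manifolds}, Comm. Math. Phys. 205 (1999).

\bibitem{OR} A. Oblomkov and L. Rozansky, \emph{Affine braid group, JM elements and knot homology}, arXiv:1702.03569.

\bibitem{OSS} P. Ozsv\'ath, A. Stipsicz and Z. Szab\'o, \emph{Unoriented knot Floer homology and the unoriented four-ball genus}, Int. Math. Res. Not. (2017).

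\bibitem{Sab} J. Sabloff, \emph{On a refinement of the non-orientable 4-genus of torus knots}, Proc. Amer. Math. Soc. Ser. B (2023).

\end{thebibliography}

\end{document}
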